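\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\vol}{vol}

\title{\bf Superpolynomial Lower Bounds for Vertex Sparsifiers\\ of Cuts and Bipartiteness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that vertex cut sparsifiers cannot have both constant quality and polynomial size. For every large $k$, there is a weighted undirected graph with $k$ terminals such that any undirected graph preserving its minimum terminal cuts within a factor $Q$ has
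\[
\exp\left(\Omega\left(\frac{\log^2 k}{Q^4(\log\log k)^3}\right)\right)
\]
vertices. The bound is unconditional and places no restriction on how the sparsifier is built. It also holds for flow sparsifiers. The proof shows that a sparsifier of our graph must be high-dimensional at many different scales.

As an application, the same bound holds for compressing instances of minimum uncut and bipartiteness ratio. Finally, we give a short $3$-approximation algorithm for the directed bipartiteness ratio that uses logarithmically many maximum flows, answering a question of Soma, Ye, and Yoshida.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be an undirected graph with positive edge weights, and let $K\subseteq V$ be a set of $k$ \emph{terminals}. For $S\subseteq K$, define
\[
\cut_G(S):=\min\{w(E(U,\overline U)) : U\subseteq V,\ U\cap K=S\}.
\]
A weighted undirected graph $H$ whose vertex set contains $K$ is a \emph{cut sparsifier of quality $Q$} if
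\[
\cut_G(S)\le \cut_H(S)\le Q\cdot\cut_G(S)\qquad(S\subseteq K).
\]
The other vertices of $H$ are called \emph{dummy} (or Steiner) vertices.

Such compression bears on the \emph{$b$-bipartiteness ratio}
\[
\beta_b(G):=\min_{x\in\{0,\pm1\}^V\setminus\{0\}}
\frac{\sum_{ij\in E}w(ij)\,|x_i+x_j|}{\sum_{i\in V}b(i)\,|x_i|},
\]
which generalizes a measure of Trevisan~\cite{Tre12}. Soma, Ye, and Yoshida~\cite{SYY25} write the numerator as a cut in an auxiliary graph and use flows to build a certificate on the weighted vertices, losing a logarithmic factor. When $b$ is supported on $K$, the ratio depends only on the minimum terminal cuts of the auxiliary graph. One would therefore like to replace the graph by one of size $k^{O(1)}$ while losing only a constant factor. The same wish arises for any problem that depends on terminal cuts or flows.

Without dummy vertices, quality $O(\log k/\log\log k)$ is achievable~\cite{Moi09,LM10} and constant quality is not~\cite{CLLM10,MM16}. With $2^{2^k}$ vertices, all terminal cuts can be preserved exactly~\cite{HKNR98}. Whether polynomially many dummy vertices suffice for constant quality has been a central question in vertex sparsification; see, e.g., \cite{Chu12,AGK14,CT24b}.

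\subsection{Our Contributions}

We answer this question in the negative.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for every sufficiently large $k$, some graph $G$ with $k$ terminals has the following property. For every $Q\ge1$, every cut sparsifier of $G$ of quality $Q$ has at least
\begin{equation}\label{eq:main}
\exp\left(\frac{c\log^2 k}{Q^4(\log\log k)^3}\right)
\end{equation}
vertices.
\end{theorem}

Thus constant quality requires $k^{(\log k)^{1-o(1)}}$ vertices, and polynomial size forces $Q\ge(\log k)^{1/4-o(1)}$. The sparsifier may have arbitrary positive real weights and need not be a minor or contraction of $G$. To our knowledge, no superpolynomial lower bound was known for unrestricted cut sparsifiers of any fixed quality $Q>1$. Table~\ref{tab:known} gives a comparison.

A \emph{flow sparsifier} of quality $Q$ routes every terminal demand that $G$ routes, and every demand that it routes can be routed in $G$ with congestion $Q$. By the max-flow min-cut theorem, it is a cut sparsifier of quality $Q$. Hence Theorem~\ref{thm:main} applies to flow sparsifiers too.

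\begin{table}[t]
\centering
\caption{Cut sparsifiers of general graphs. Here $C$ is the total weight incident to the terminals when the weights are integers.}\label{tab:known}
\begin{tabular}{llll}
Reference & Bound & Quality & Number of vertices\\ \hline\hline
\cite{Moi09,LM10} & upper & $O(\log k/\log\log k)$ & $k$\\
\cite{HKNR98} & upper & $1$ & $2^{2^k}$\\
\cite{Chu12}; \cite{KW20} & upper & $O(1)$; $1$ & $O(C^3)$\\ \hline
\cite{MM16} & lower & $\Omega(\sqrt{\log k}/\log\log k)$ & $k$\\
\cite{KR13,KR14} & lower & $1$ & $2^{\Omega(k)}$\\
\bf This work & lower & $O(1)$ & $k^{(\log k)^{1-o(1)}}$\\
\bf This work & lower & $(\log k)^{1/4-o(1)}$ & $k^{O(1)}$\\ \hline
\end{tabular}
\end{table}

We do not improve the approximation ratio for the undirected bipartiteness ratio. The optimal size of constant-quality sparsifiers also remains open.

\subsection{Application to Min Uncut}

Let $\mathcal A$ be $\{\pm1\}$ or $\{0,\pm1\}$. For $y\in\mathcal A^K$, put
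\[
\cost^{\mathcal A}_G(y):=\min\Big\{\sum_{ij\in E}w(ij)\,|x_i+x_j| : x\in\mathcal A^V,\ x|_K=y\Big\}.
\]
For $\mathcal A=\{\pm1\}$, this is twice the minimum uncut weight when the sides of the terminals are prescribed. For $\mathcal A=\{0,\pm1\}$, it determines $\beta_b(G)$ for every $b$ supported on $K$.

\begin{theorem}\label{thm:uncut}
For every sufficiently large $k$, there is a graph $G^\circ$ with $k$ terminals such that, for either choice of $\mathcal A$ and any $Q\ge1$, every graph $H$ with
\[
\cost^{\mathcal A}_{G^\circ}(y)\le\cost^{\mathcal A}_H(y)\le Q\cdot\cost^{\mathcal A}_{G^\circ}(y)\qquad(y\in\{\pm1\}^K)
\]
has at least the number of vertices in \eqref{eq:main}.
\end{theorem}

\subsection{Directed Bipartiteness Ratio}

The directed ratio of \cite{SYY25}, recalled in Section~\ref{sec:directed}, is represented there with four dummy vertices per arc. That paper gives a polynomial-time $O(\log n)$-approximation for $n$-vertex digraphs and asks for one as fast as its undirected algorithm. In this case the dummy vertices can be removed at a constant loss.

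\begin{theorem}\label{thm:directed}
For positive integer weights $w$ and $b$, the directed $b$-bipartiteness ratio has a $3$-approximation algorithm that uses $O(\log(2w(E)b(V)))$ undirected maximum flow computations on graphs of linear size.
\end{theorem}

For polynomially bounded weights, this takes almost-linear time by~\cite{CKL22}. The proof is elementary and independent of Theorem~\ref{thm:main}.

\subsection{Our Technique}

\subsubsection*{The hard graph}
The terminals form a grid in $[0,1]^d$, with $d\approx\log k/\log\log k$. We extend functions from the terminals to the whole graph, paying their total variation. The graph is designed so that extending the linear function $\ip{\xi,\cdot}$ costs $O(1)$ for every $\xi\in\{\pm1\}^d$, while extending a single coordinate already costs $\Omega(1)$. A good sparsifier inherits both properties.

\subsubsection*{High dimension at many scales}
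In the sparsifier, average the cheap extensions $f_\xi$ to obtain the map $\Phi=\E_\xi[\xi f_\xi]$ into $\R^d$. It extends the coordinates of the terminals. Suppose that the image of $\Phi$ looks low-dimensional at some small scale $\sigma$. We then compose $\Phi$ with a Lipschitz map that moves points very little and whose Jacobian $J$ has small trace. For most $\xi$, the vector $J\xi$ is much shorter than $\xi$. The composition therefore extends the coordinates too cheaply, which is a contradiction.

The main difficulty is that the signs $\xi$ for which $f_\xi$ varies near a given point may be exactly the exceptional ones. We handle them by integrating by parts against the flows that certify the cost of the coordinates. This bounds their contribution by their probability times $d^{O(1)}/\sigma$. For constant $Q$, the argument works at $\Omega(d/\log d)$ scales, and each scale multiplies the number of points by $e^{\Omega(d)}$.

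\subsection{Related work}

Cut and flow sparsifiers were introduced in \cite{Moi09,LM10}. Polynomial size and quality $1+\varepsilon$ are possible for quasi-bipartite graphs~\cite{AGK14} and, for cuts, planar graphs~\cite{CT25}. The closest lower bounds we know are those of Chen and Tan~\cite{CT24a,CT24b} and Chen, Tan, and Yang~\cite{CTY26}. They concern flow sparsifiers obtained by contraction and the related $0$-extension problem.

Several of our ingredients come from elsewhere. Representing a perimeter by cuts in a weighted cell complex or grid goes back to Sullivan~\cite{Sul90} and Boykov and Kolmogorov~\cite{BK03}. To our recollection, cells of rounded linear forms also underlie the recent sparsest cut constructions in~\cite{Ope26}. The Lipschitz map of Section~\ref{sec:map} is the $Q$-aggregation estimator of Dai, Rigollet, and Zhang~\cite{DRZ12}, and our estimate for it combines an oracle inequality of their type with Stein's identity. The principle that independent divergence-free flows force full dimension is known in geometric measure theory; see De Philippis and Rindler~\cite{DR16}. We prove the quantitative statement that we need directly.

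\section{Preliminaries}

\paragraph{Notation.}
Logarithms are natural. We write $\norm{\cdot}$ for the Euclidean norm and $B(z,r)$ for a closed Euclidean ball. Expectations over $\xi$ are uniform on $\{\pm1\}^d$, and $Z$ is a standard Gaussian vector in $\R^d$. In undirected graphs we delete loops, merge parallel edges, and orient each edge arbitrarily. For an edge $e=(u,u')$ and a function $f$ on the vertices, let $\nabla f(e):=f(u')-f(u)$. For real-valued $f$ and $y\in\R^K$, define
\[
\TV_G(f):=\sum_e w(e)|\nabla f(e)|,\qquad
\Lambda_G(y):=\min\{\TV_G(f):f|_K=y\}.
\]

\begin{lemma}\label{lem:level}
We have $\Lambda_G(y)=\int_\R\cut_G(\{t\in K:y(t)>\lambda\})\,d\lambda$. In particular, a cut sparsifier $H$ of quality $Q$ satisfies $\Lambda_G\le\Lambda_H\le Q\Lambda_G$.
\end{lemma}
\begin{proof}
The value $\TV_G(f)$ is the integral over $\lambda$ of the weight of the cut $\{f>\lambda\}$, which gives ``$\ge$''. Conversely, let $a_1<\dots<a_r$ be the values of $y$, and let $U_i$ attain $\cut_G(\{y>a_i\})$. Then $a_1+\sum_{i<r}(a_{i+1}-a_i)\mathbf 1_{U_i}$ extends $y$, and the triangle inequality gives ``$\le$''.
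\end{proof}

\begin{lemma}\label{lem:flow}
For every $y\in\R^K$, there are $\phi\in\R^E$ and $h\in\R^K$ such that $|\phi(e)|\le w(e)$ for all $e$, $\ip{h,y}=\Lambda_G(y)$, and
\begin{equation}\label{eq:flow}
\sum_e\phi(e)\nabla f(e)=\sum_{t\in K}h(t)f(t)\qquad(f\in\R^V).
\end{equation}
Moreover, $\ip{h,y'}\le\Lambda_G(y')$ for every $y'\in\R^K$.
\end{lemma}
\begin{proof}
Write $\Lambda_G(y)=\min_{f|_K=y}\max_{|\phi|\le w}\sum_e\phi(e)\nabla f(e)$ and apply linear programming duality. After the exchange, the inner minimum is finite only if $\phi$ is conserved at all nonterminals. This is \eqref{eq:flow}, with $h$ the net inflow at the terminals. For the last claim, apply \eqref{eq:flow} to an optimal extension of $y'$.
\end{proof}

\subsection{A Concentration Inequality}

\begin{lemma}\label{lem:conc}
Let $J$ be a symmetric matrix with $0\preceq J\preceq2I$. For every $s>0$,
\[
\Pr_\xi\big(\norm{J\xi}^2>4\tr J+16s\big)\le e^{-s}.
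\]
\end{lemma}
\begin{proof}
Let $\lambda_i\in[0,2]$ be the eigenvalues of $J$. Using $\cosh a\le e^{a^2/2}$,
\[
\E_\xi e^{\norm{J\xi}^2/16}
=\E_Z\E_\xi e^{\ip{JZ,\xi}/\sqrt8}
\le\E_Z e^{\norm{JZ}^2/16}
=\prod_i(1-\lambda_i^2/8)^{-1/2}
\le e^{\sum_i\lambda_i^2/8}\le e^{\tr J/4}.
\]
Now apply Markov's inequality.
\end{proof}

\subsection{Two Useful Results on Lipschitz Maps}

\begin{fact}[Moreau~\cite{Mor65}]\label{fact:prox}
Let $g:\R^d\to\R\cup\{+\infty\}$ be proper, closed, and convex. The map $v\mapsto\arg\min_a\{g(a)+\frac12\norm{a-v}^2\}$ is well defined, $1$-Lipschitz, and the gradient of a convex function.
\end{fact}

\begin{fact}[Gaussian integration by parts; see \cite{Ste81}]\label{fact:stein}
Let $\Psi:\R^d\to\R^d$ be Lipschitz, let $J$ be its almost everywhere defined Jacobian, and let $\sigma>0$. Then $\overline\Psi(z):=\E\Psi(z+\sigma Z)$ is smooth with Jacobian $\E J(z+\sigma Z)$, and
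\[
\E\ip{Z,\Psi(z+\sigma Z)}=\sigma\E\tr J(z+\sigma Z).
\]
\end{fact}

\section{Lower Bound for Cut Sparsifiers}

We first construct the graph. We then show that any graph sharing three of its properties is large.

\subsection{A Graph from a Hyperplane Arrangement}

Let $d\ge2$ be even. The hyperplanes
\[
\{\theta\in\R^d:\ip{\xi,\theta}=r\}\qquad(\xi\in\{\pm1\}^d,\ r\in\mathbb Z)
\]
divide $(0,1)^d$ into finitely many open convex \emph{cells}. Independently, divide $(0,1)^d$ into $d^d$ subcubes of side $1/d$, and let $t(\theta)$ be the center of the subcube containing $\theta$. The graph $G_d$ is defined as follows.
\begin{itemize}
\item The terminals are the $d^d$ centers, and the other vertices are the cells.
\item Two cells sharing a $(d-1)$-dimensional facet $F$ are joined by an edge of weight $\vol_{d-1}(F)/\sqrt d$.
\item A cell and a terminal are joined by an edge whose weight is the volume of the intersection of the cell with the terminal's subcube, if this volume is positive.
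\end{itemize}
Let $p(t)\in[0,1]^d$ be the position of terminal $t$. We regard each coordinate $p_j$, and each combination $\ip{\xi,p}$, as an element of $\R^K$.

\begin{lemma}\label{lem:graph}
For all $\xi\in\{\pm1\}^d$, $j\in[d]$, and $y\in\R^K$,
\[
\Lambda_{G_d}(\ip{\xi,p})\le\tfrac52,\qquad
\Lambda_{G_d}(p_j)\ge\tfrac14,\qquad
\Lambda_{G_d}(y)\le\norm y_\infty.
\]
\end{lemma}
\begin{proof}
Regard a function $f$ on the cells as a step function on $(0,1)^d$. Every facet has unit normal $\xi/\sqrt d$ for some $\xi$. Its weight is therefore the $(d-1)$-dimensional volume of its projection along the $j$th axis, \emph{for every} $j$. Almost every line parallel to this axis meets the hyperplanes inside the cube only in the relative interiors of facets. Hence, if $f$ equals $y$ on the terminals, then for every $j$,
\begin{equation}\label{eq:lines}
\TV_{G_d}(f)=\int\operatorname{var}_\ell(f)\,d\ell+\int_{(0,1)^d}|f(\theta)-y(t(\theta))|\,d\theta.
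\end{equation}
Here $\ell$ ranges over the unit segments of the cube parallel to the $j$th axis, parametrized by $(0,1)^{d-1}$, and $\operatorname{var}_\ell(f)$ is the sum of the absolute jumps of $f$ along $\ell$.

For the first bound, take $f(\theta)=\lfloor\ip{\xi,\theta}\rfloor$, which is constant on each cell. It has one unit jump on almost every segment. Also $|f(\theta)-\ip{\xi,t(\theta)}|\le1+d\cdot\frac1{2d}=\frac32$.

For the second bound, fix $f$ and $\ell$, and let $a$ be a value that $f$ takes on $\ell$. Since $|f-a|\le\operatorname{var}_\ell(f)$ on $\ell$,
\[
\operatorname{var}_\ell(f)+\int_\ell|f(\theta)-t_j(\theta)|\ge\int_\ell|a-t_j(\theta)|\ge\tfrac14.
\]
The last step pairs the $d$ values of $t_j$ into pairs that differ by $1/2$. Integrating over $\ell$ gives the bound.

For the third bound, take $f=0$ on all cells.
\end{proof}

The next theorem is the core of the paper. It is proved in the remaining subsections.

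\begin{theorem}\label{thm:core}
Let $d\ge3$ and $A\ge1$ satisfy $D:=d/A^2\ge10^5\log d$. Let $H$ be a graph with $n$ vertices and terminal set $K$, and let $p:K\to[0,1]^d$. Suppose that
\begin{enumerate}
\item[(a)] $\Lambda_H(\ip{\xi,p})\le A$ for all $\xi\in\{\pm1\}^d$;
\item[(b)] $\Lambda_H(p_j)\ge1$ for all $j\in[d]$;
\item[(c)] $\Lambda_H(y)\le A\norm y_\infty$ for all $y\in\R^K$.
\end{enumerate}
Then $\log n\ge D^2/(10^8\log d)$.
\end{theorem}

\subsection{A Lipschitz Map with Small Trace}\label{sec:map}

For a finite set $P\subseteq\R^d$, write $N_r(z):=|P\cap B(z,r)|$. The following lemma turns slow growth of $N_r$ into a map whose Jacobian has small trace.

\begin{lemma}\label{lem:map}
Let $d\ge10$ and $\sigma>0$. Let $X,P\subseteq\R^d$ be nonempty, with $\log|P|\le d^2$ and $N_\sigma(z)\ge1$ for all $z\in X$. Put $\Delta(z):=\log(N_{d^2\sigma}(z)/N_\sigma(z))$. There is a Lipschitz map $\Psi:\R^d\to\R^d$ whose Jacobian $J$ is symmetric and satisfies $0\preceq J\preceq2I$ almost everywhere, such that for every $z\in X$,
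\[
\E\tr J(z+\sigma Z)\le18(\Delta(z)+1),\qquad
\norm{\E\Psi(z+\sigma Z)-z}\le7d\sigma.
\]
\end{lemma}
\begin{proof}
\emph{Choosing centers.} Among the points of $X$ at distance more than $2\sigma$ from all centers chosen so far, choose one maximizing $N_\sigma$, and repeat. The balls $B(c,\sigma)$ around the centers are disjoint and each meets $P$. So the process ends with a finite set $\mathcal C$ of centers. For $z\in X$, the first center $c_0$ chosen within distance $2\sigma$ of $z$ satisfies
\begin{equation}\label{eq:center}
\norm{c_0-z}\le2\sigma,\qquad N_\sigma(c_0)\ge N_\sigma(z).
\end{equation}

\emph{Defining the map.} For a probability distribution $\pi$ on $\mathcal C$, let $\bar c(\pi):=\sum_c\pi_c\,c$ and
\[
F_v(\pi):=\tfrac12\norm{\bar c(\pi)-v}^2+\sum_c\pi_c\Big(\tfrac12\norm{c-v}^2-18\sigma^2\log N_\sigma(c)\Big).
\]
Set $\Psi(v):=\bar c(\pi)$ for a minimizer $\pi$ of $F_v$. Up to a term depending only on $v$, the objective is $\frac12\norm{\bar c(\pi)-2v}^2+\mathcal L(\pi)$, where $\mathcal L$ is linear and does not depend on $v$. The function $g(a):=\min\{\mathcal L(\pi):\bar c(\pi)=a\}$, taken to be $+\infty$ outside the convex hull of $\mathcal C$, is proper, closed, and convex. By Fact~\ref{fact:prox}, $\Psi$ is well defined, $2$-Lipschitz, and the gradient of a convex function. This gives the claims on $J$.

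\emph{Estimating the trace.} Fix $z\in X$ and $c_0$ as in \eqref{eq:center}. Let $v=z+\sigma Z$, let $\pi$ minimize $F_v$, and write
\[
a_c:=(c-z)/\sigma,\qquad \bar a:=\sum_c\pi_ca_c=(\Psi(v)-z)/\sigma.
\]
Compare $\pi$ with the point mass at $c_0$. Dividing by $\sigma^2$ and subtracting $\norm Z^2$ gives
\[
\tfrac12\norm{\bar a}^2+\tfrac12\sum_c\pi_c\norm{a_c}^2-2\ip{Z,\bar a}-18\sum_c\pi_c\log\frac{N_\sigma(c)}{N_\sigma(c_0)}
\le\norm{a_{c_0}}^2-2\ip{Z,a_{c_0}}.
\]
Add $3\ip{Z,\bar a}$ to both sides and bound the average over $\pi$ by a maximum. Since $\norm{a_{c_0}}\le2$,
\[
\ip{Z,\bar a}+\tfrac12\norm{\bar a}^2
\le\max_c\Big\{3\ip{Z,a_c}-\tfrac12\norm{a_c}^2+18\log\frac{N_\sigma(c)}{N_\sigma(c_0)}\Big\}+4-2\ip{Z,a_{c_0}}.
\]
We have $\max_cY_c\le18\log\sum_ce^{Y_c/18}$ for any reals $Y_c$, and $\E e^{\ip{Z,a}/6}=e^{\norm a^2/72}$. Jensen's inequality therefore yields
\[
\E\ip{Z,\bar a}+\tfrac12\E\norm{\bar a}^2
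\le18\log\Big(\sum_c\frac{N_\sigma(c)}{N_\sigma(c_0)}\,e^{-\norm{a_c}^2/72}\Big)+4.
\]
The centers with $\norm{a_c}\le d^2-1$ have disjoint balls $B(c,\sigma)$ inside $B(z,d^2\sigma)$, so their values $N_\sigma(c)$ sum to at most $N_{d^2\sigma}(z)$. The other centers contribute at most $|P|e^{-(d^2-1)^2/72}\le1$ to $\sum_cN_\sigma(c)e^{-\norm{a_c}^2/72}$. Together with \eqref{eq:center}, this gives
\[
\E\ip{Z,\bar a}+\tfrac12\E\norm{\bar a}^2\le18(\Delta(z)+\log2)+4\le18(\Delta(z)+1).
\]
By Fact~\ref{fact:stein}, $\E\ip{Z,\bar a}=\E\tr J(z+\sigma Z)\ge0$. This proves the trace bound. It also shows that $\E\norm{\bar a}^2\le36(d^2+1)\le49d^2$, which gives the second bound.
\end{proof}

\subsection{Flows Force Growth at Every Scale}

We now work under the hypotheses of Theorem~\ref{thm:core}. Note that $d\ge D\ge10^5$ and $A\le\sqrt d$. We may assume $\log n\le d^2/4$, since otherwise the conclusion holds.

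\subsubsection{The embedding and the flows}

By (a), each $\ip{\xi,p}$ has an extension $f_\xi$ with $\TV_H(f_\xi)\le A$. Truncating its values, we may assume $|f_\xi|\le d$. Let $\Gamma$ be the space obtained from $H$ by replacing every edge with a unit interval, and extend each $f_\xi$ linearly along the edges. Define
\[
\Phi:=\E_\xi[\xi f_\xi]:\Gamma\to\R^d,\qquad \delta(e):=\E_\xi|\nabla f_\xi(e)|.
\]
Then $\Phi=p$ on $K$. Bessel's inequality gives $\norm\Phi\le d$, and the triangle inequality gives
\begin{equation}\label{eq:edge}
\norm{\nabla\Phi(e)}\le\sqrt d\,\delta(e).
\end{equation}
Let $\mu$ be the measure on $\Gamma$ with constant density $w(e)\delta(e)$ on each edge $e$. Then
\[
1\le\Lambda_H(p_1)\le\TV_H(\Phi_1)\le\mu(\Gamma)=\E_\xi\TV_H(f_\xi)\le A.
\]

Apply Lemma~\ref{lem:flow} to each $p_j$ to obtain $\phi_j$ and $h_j$, and write $\phi(e):=(\phi_1(e),\dots,\phi_d(e))$. We have
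\begin{equation}\label{eq:flows}
\norm{\phi(e)}\le\sqrt d\,w(e),\qquad \ip{h_j,p_j}\ge1,\qquad \norm{h_j}_1\le A.
\end{equation}
The second bound uses (b). The third follows from (c) by taking $y'$ in Lemma~\ref{lem:flow} to be the sign vector of $h_j$.

\subsubsection{The scales}

Let $L:=\lfloor D/(10^4\log d)\rfloor\ge10$, and let $\sigma_i:=d^{-2i}$ for $1\le i\le L+1$. Then
\begin{equation}\label{eq:s}
\log(d^3/\sigma_i)\le(2L+5)\log d\le3D/10^4.
\end{equation}
Put $X:=\Phi(\Gamma)$. Let $P\subseteq X$ consist of the images of the vertices and, for each edge, at most $2d/\sigma_{L+1}$ further points, chosen so that every point of $X$ is within $\sigma_{L+1}$ of $P$. This is possible because each edge is mapped to a segment of length at most $2d$. Since $|P|\le n^2d^3/\sigma_{L+1}$,
\begin{equation}\label{eq:P}
\log|P|\le2\log n+3D/10^4\le d^2.
\end{equation}
For $2\le i\le L+1$, define
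\[
\Delta_i(z):=\log\frac{N_{\sigma_{i-1}}(z)}{N_{\sigma_i}(z)}\quad(z\in X),\qquad
\overline\Delta_i:=\frac1{\mu(\Gamma)}\int_\Gamma\Delta_i(\Phi(u))\,d\mu(u).
\]

\begin{lemma}\label{lem:scale}
For every $2\le i\le L+1$, we have $\overline\Delta_i\ge7D/10^4$.
\end{lemma}
\begin{proof}
Put $\sigma:=\sigma_i\le d^{-4}$ and $s:=\log(d^3/\sigma)$. Take $\Psi$ and $J$ from Lemma~\ref{lem:map}, setting $J=0$ on the exceptional null set. Let $\overline\Psi(z):=\E\Psi(z+\sigma Z)$ and $\Theta:=\overline\Psi\circ\Phi$. We bound the quantity
\[
T:=\sum_e\ip{\phi(e),\nabla\Theta(e)}
\]
from both sides.

\emph{Lower bound.} On the terminals, $\norm{\Theta-p}\le7d\sigma$. By \eqref{eq:flow} and \eqref{eq:flows},
\begin{equation}\label{eq:lower}
T=\sum_j\sum_{t\in K}h_j(t)\Theta_j(t)\ge d(1-7d\sigma A)\ge d/2.
\end{equation}

\emph{An integral formula.} Let $\gamma$ be the density of $\sigma Z$. For $v\in\R^d$ and $u\in\Gamma$, put $\rho_v(u):=\gamma(v-\Phi(u))$, so that $\int\rho_v(u)\,dv=1$. By Fact~\ref{fact:stein}, the Jacobian of $\overline\Psi$ at $\Phi(u)$ is $\int\rho_v(u)J(v)\,dv$. Apply the chain rule along each edge and use $\nabla\Phi(e)=\E_\xi[\xi\,\nabla f_\xi(e)]$. This gives
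\[
T=\int_{\R^d}\E_\xi I(v,\xi)\,dv,\qquad
I(v,\xi):=\sum_e\ip{\phi(e),J(v)\xi}\,\nabla f_\xi(e)\int_e\rho_v(u)\,du.
\]
Call $(v,\xi)$ \emph{good} if $\norm{J(v)\xi}^2\le4\tr J(v)+16s$, and \emph{bad} otherwise. Split $T=T_{\rm good}+T_{\rm bad}$ accordingly.

\emph{Good pairs.} By Cauchy--Schwarz and \eqref{eq:flows}, a good pair satisfies
\[
|\ip{\phi(e),J(v)\xi}|\le\sqrt d\,w(e)\sqrt{4\tr J(v)+16s}.
\]
The right side does not depend on $\xi$. Averaging $|\nabla f_\xi(e)|$ over $\xi$ therefore gives
\begin{align}
|T_{\rm good}|
&\le\sqrt d\int_\Gamma\E_Z\sqrt{4\tr J(\Phi(u)+\sigma Z)+16s}\;d\mu(u)\notag\\
&\le\sqrt d\,A\sqrt{72(\overline\Delta_i+1)+16s}.\label{eq:good}
\end{align}
The second step uses Jensen's inequality, Lemma~\ref{lem:map}, and $\mu(\Gamma)\le A$.

\emph{Bad pairs.} Fix $(v,\xi)$ and let $a:=J(v)\xi$, so that $\norm a\le2\sqrt d$. Write $\rho_v'$ for the derivative along an edge. Integration by parts gives
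\[
\nabla f_\xi(e)\int_e\rho_v\,du=\nabla(\rho_vf_\xi)(e)-\int_ef_\xi\,\rho_v'\,du.
\]
The vector $a$ does not depend on the edge, so we can apply \eqref{eq:flow} to the function $\rho_vf_\xi$:
\[
I(v,\xi)=\sum_ja_j\sum_{t\in K}h_j(t)\rho_v(t)f_\xi(t)-\sum_e\ip{\phi(e),a}\int_ef_\xi\,\rho_v'\,du.
\]
Since $|f_\xi|\le d$, we obtain a bound that is independent of $\xi$:
\[
|I(v,\xi)|\le M(v):=2d^{3/2}\sum_j\sum_{t\in K}|h_j(t)|\rho_v(t)+2d^2\sum_ew(e)\int_e|\rho_v'|\,du.
\]
For a point $u$ inside an edge $e$, differentiating the Gaussian density and using \eqref{eq:edge} gives
\[
\int_{\R^d}|\rho_v'(u)|\,dv=\frac{\E|\ip{Z,\nabla\Phi(e)}|}{\sigma}\le\frac{\sqrt d\,\delta(e)}{\sigma}.
\]
Hence $\int M(v)\,dv\le2d^{5/2}A(1+1/\sigma)\le4d^{5/2}A/\sigma$. By Lemma~\ref{lem:conc}, for each $v$ the bad signs $\xi$ have probability at most $e^{-s}=\sigma/d^3$. Therefore
\begin{equation}\label{eq:bad}
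|T_{\rm bad}|\le4A/\sqrt d\le4\le d/4.
\end{equation}

\emph{Conclusion.} Combining \eqref{eq:lower}, \eqref{eq:good}, and \eqref{eq:bad}, we get
\[
72(\overline\Delta_i+1)+16s\ge\frac d{16A^2}=\frac D{16}.
\]
Now $16s\le48D/10^4$ by \eqref{eq:s}, and $72\le72D/10^4$. So $72\overline\Delta_i\ge505D/10^4$, which proves the lemma.
\end{proof}

\subsection{Putting Things Together}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
For each $z\in X$, the sum $\sum_{i=2}^{L+1}\Delta_i(z)$ telescopes and is at most $\log|P|$. Averaging over $\mu$ and applying Lemma~\ref{lem:scale} and \eqref{eq:P},
\[
7LD/10^4\le\log|P|\le2\log n+3D/10^4.
\]
Thus $\log n\ge2LD/10^4$. Since $L\ge D/(2\cdot10^4\log d)$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $d$ be the largest even integer with $d^d\le k$, so that $d=\Theta(\log k/\log\log k)$. For large $k$ we have $d\ge100$. Form $G$ from $G_d$ by multiplying all weights by $4$ and adding $k-d^d$ isolated terminals.

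Let $H$ be a sparsifier of $G$ of quality $Q$, with $n$ vertices. It remains one when the added terminals are treated as nonterminals in both graphs, because we then minimize both cut values over their sides. By Lemmas~\ref{lem:level} and~\ref{lem:graph}, $H$ satisfies (a)--(c) with $A=10Q$. Put $D:=d/A^2$. We claim that
\[
\log n\ge\frac{D^2}{10^8\log d}=\frac{d^2}{10^{12}Q^4\log d}.
\]
If $D\ge10^5\log d$, this is Theorem~\ref{thm:core}. Otherwise the right side is less than $100\log d\le\log k\le\log n$. Substituting the value of $d$ gives \eqref{eq:main}.
\end{proof}

At most $2^d(d+1)$ of the hyperplanes meet the cube, so $G_d$ itself has $\exp(O(d^2))$ vertices. For this graph and constant $Q$, our bound is therefore tight up to a factor $O(\log d)$ in the exponent.

\section{Application to Minimum Uncut}

\begin{proof}[Proof of Theorem~\ref{thm:uncut}]
Take $G$ from Theorem~\ref{thm:main}. Form $G^\circ$ by replacing each edge with a path of two edges, both of the original weight. For $y\in\{\pm1\}^K$, let $S_y:=\{t:y(t)=1\}$.

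In any graph, the minimum total variation of an $\mathcal A$-valued extension of $y$ is $2\cut(S_y)$. Indeed, Lemma~\ref{lem:level} gives the lower bound, and a minimum cut attains it. Since $\min_{a\in\mathcal A}(|x_i+a|+|a+x_j|)=|x_i-x_j|$ for $x_i,x_j\in\mathcal A$, it follows that
\[
\cost^{\mathcal A}_{G^\circ}(y)=2\cut_G(S_y).
\]

In particular, the all-ones assignment has cost zero in $G^\circ$, and hence in $H$. Let $x^*$ be a zero-cost extension of it in $H$, so that $x^*_i=-x^*_j$ on every edge. The zeros of $x^*$ form a union of components without terminals. We delete these components, which changes neither the costs nor the terminal cuts.

The substitution $f_i:=x_i^*x_i$ is now a bijection on $\mathcal A$-valued assignments. It preserves terminal values and satisfies $|x_i+x_j|=|f_i-f_j|$ on every edge. Consequently $\cost^{\mathcal A}_H(y)=2\cut_H(S_y)$. Thus $H$ is a cut sparsifier of $G$ of quality $Q$, and Theorem~\ref{thm:main} applies.
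\end{proof}

\section{Directed Bipartiteness Ratio}\label{sec:directed}

Let $G=(V,E,w)$ be a loopless digraph, and let $x\in\{0,\pm1\}^V$ have support $S\ne\emptyset$. In the definition of \cite{SYY25}, an arc $(i,j)$ has penalty $0$ if $(x_i,x_j)$ is $(1,-1)$ or $(0,0)$, penalty $1$ if exactly one end lies in $S$, and penalty $2$ otherwise. Let $\psi(x)$ be the total weighted penalty. The directed $b$-bipartiteness ratio is the minimum of $\psi(x)/b(S)$.

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
Let $\nu(i)$ be the smaller of the weighted in-degree and out-degree of $i$. Set $x^*_i=1$ if the in-degree attains this minimum, and $x^*_i=-1$ otherwise. Let $\partial S$ be the set of arcs with exactly one end in $S$, and define $F(S):=w(\partial S)+2\nu(S)$.

Call an end of an arc \emph{wrong} if it is a head labeled $1$ or a tail labeled $-1$. The penalty of an arc is at least its number of wrong ends. The wrong ends have total weight at least $\nu(S)$, so
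\[
\psi(x)\ge\max\{w(\partial S),\nu(S)\}\ge F(S)/3.
\]
Conversely, suppose that $x$ agrees with $x^*$ on $S$. Then the wrong ends have total weight exactly $\nu(S)$, and every arc of penalty $2$ has one. Hence $\psi(x)\le F(S)$. It therefore suffices to minimize $F(S)/b(S)$.

Given $\lambda>0$, ignore the arc directions, join a source to each $i$ with capacity $\lambda b(i)$, and join each $i$ to a sink with capacity $2\nu(i)$. The cut whose source side meets $V$ in $S$ has value $F(S)+\lambda b(V\setminus S)$. So one minimum cut computation finds a set with $F(S)/b(S)<\lambda$ if there is one. All ratios lie in $[0,3w(E)]$, and distinct ratios differ by at least $b(V)^{-2}$. Binary search thus finds a minimizer with $O(\log(2w(E)b(V)))$ computations.
\end{proof}

\end{document}
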